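\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\GG{{\mathbb G}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Qbar{{\overline{\QQ}}}
\def\Ccal{{\mathcal C}}
\def\Hcal{{\mathcal H}}
\def\Ocal{{\mathcal O}}
\def\Scal{{\mathcal S}}
\def\Xcal{{\mathcal X}}
\def\ofr{{\mathfrak o}}

\newcommand\Aut{\operatorname{Aut}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\var{\operatorname{var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the Shafarevich conjecture for surfaces with $K^2=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

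\begin{abstract}
The Shafarevich conjecture predicts that a number field carries only finitely
many canonically polarized surfaces with given invariants and good reduction
outside a given finite set of primes. We prove this for all surfaces with
$K^2=1$ and $p_g>0$, and for the Godeaux surfaces whose torsion group has order
$2$, $4$ or $5$. The argument uses period maps, although the Torelli theorem
fails for these surfaces when $p_g\le 1$.
\end{abstract}

\maketitle

\section*{Introduction}
Faltings \cite{faltings} proved that over a number field there are only finitely
many curves of given genus $\ge 2$ with good reduction outside a given finite
set of primes. The same is expected of varieties with ample canonical bundle and
given Hilbert polynomial. This is the Shafarevich conjecture, and it is open
already for surfaces. The classical way to establish a case of it is to attach
an abelian variety to each variety and to invoke a Torelli theorem. Andr\'e
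\cite{andre} did so for the analogous problem about polarized hyperk\"ahler
varieties, and Javanpeykar and Loughran \cite{jl1, jl2} for certain complete
intersections and for sextic surfaces. A different method, due to Lawrence and
Sawin \cite{ls} and extended by Kr\"amer and Maculan \cite{km}, applies to
varieties of large irregularity.

We consider here the smallest surfaces of general type, those with $K^2=1$. They
are regular and have $p_g\le 2$. The case $p_g=2$ reduces quickly to that of
curves, but the other two do not. The surfaces with $p_g=1$ are the classical
counterexamples to the Torelli theorem: their period map has fibers of dimension
one and two \cite{cat79, cat80, todorov, usui}. Those with $p_g=0$, the
\emph{Godeaux surfaces}, have a constant period map. The first homology group of
a Godeaux surface is cyclic of order at most $5$. Our main result, Theorem
\ref{thm:main}, proves the Shafarevich conjecture for $K^2=1$ when $p_g>0$, and
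when $p_g=0$ and this order is $2$, $4$ or $5$. We know of no earlier proof for
any of these classes with $p_g\le 1$. The orders $1$ and $3$ remain open, and
the finiteness that we obtain is not effective.

What replaces the Torelli theorem is a bound on the extent to which it fails.
The integral points of the moduli space lie in finitely many fibers of a suitable
period map. A fiber of dimension one is harmless, because a curve in the moduli
stack is hyperbolic and so has finitely many integral points. We therefore only
need to control fibers of dimension $\ge 2$, and their tangent spaces can be
computed on a single curve of arithmetic genus two in the surface. For a Godeaux
surface with $2$-torsion, where we use the periods of the unramified double
cover, there are no such fibers. For $p_g=1$ they consist of surfaces with
involutions, whose fixed curves supply the missing information. For a Godeaux
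surface with $5$-torsion we find an abelian variety in the cohomology of an
associated quintic threefold.

The paper is organized as follows. Section 1 collects what we need about
varieties with a dense set of integral points. This material is essentially
known, compare \cite{andre, ullmo, jl3}. Section 2 applies it to families of
surfaces with arbitrary $K^2$ and leads up to a dimension bound for the set of
surfaces with good reduction, Corollary \ref{cor:bound}. Section 3 treats the
surfaces with $K^2=1$ one class at a time.

We fix an embedding $\Qbar\subset\CC$. Varieties are irreducible and defined over
$\Qbar$ unless we say otherwise, and topological notions refer to complex points.
A \emph{number ring} is the ring $\ofr$ of $\Sigma$-integers in a number field
$k$, with $\Sigma$ a finite set of primes. To \emph{enlarge} it is to enlarge $k$
and $\Sigma$. A surface is \emph{canonically polarized} if it is smooth,
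projective and geometrically connected and has ample canonical bundle. Such a
surface over $k$ has \emph{good reduction outside $\Sigma$} if it is the generic
fiber of a smooth proper $\ofr$-scheme whose fibers are all canonically
polarized.

\section{Period maps and integral points}

\subsection*{Dense integral points}
Our arguments are phrased in terms of the following notion.

\begin{definition}
A variety $B$ has \emph{dense integral points} if it has a separated model of
finite type over some number ring $\ofr$ whose $\ofr$-points are Zariski dense
in $B$.
\end{definition}

Any two models become isomorphic after we enlarge $\ofr$, so the choice of model
is immaterial.

\begin{lemma}\label{lemma:lift}
If $B$ has dense integral points, then so has its normalization. If $B$ is in
addition normal, then so have its connected finite \'etale covers and the
$\GG_m$-torsors over it.
\end{lemma}
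\begin{proof}
After enlarging $\ofr$, the morphism in question extends to a morphism of models
that is finite, resp.\ finite \'etale, resp.\ a $\GG_m$-torsor. In the first case
an $\ofr$-point whose generic point lies in the normal locus lifts, because
$\ofr$ is integrally closed. In the second case the fibers over the
$\ofr$-points are finite \'etale $\ofr$-schemes of a fixed degree, and by
Hermite's theorem they all split over a single enlargement of $\ofr$. In the
third case we enlarge $\ofr$ to a principal ideal domain with infinitely many
units. Every $\ofr$-point then has infinitely many lifts.
\end{proof}

\begin{lemma}\label{lemma:constant}
Let $N$ be a smooth curve of negative Euler characteristic, or a fine moduli
space of polarized abelian varieties with level structure. If $B$ has dense
integral points, then every morphism $B_\CC\to N_\CC$ is constant.
\end{lemma}
\begin{proof}
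A nonconstant morphism is defined over a finitely generated $\Qbar$-algebra, and
a general specialization of it is a nonconstant morphism $B\to N$ over $\Qbar$.
This extends to models over some number ring. A model of $N$ has only finitely
many points over that ring, by the theorems of Siegel and Faltings
\cite{faltings}. So a dense subset of $B$ has finite image, which is a
contradiction.
\end{proof}

\subsection*{Two consequences}
We say that an effective Hodge structure of weight two is \emph{of K3 type} if
$h^{2,0}=1$.

\begin{proposition}\label{prop:vhs}
Let $B$ be a normal variety with dense integral points and let $\HH$ be a
polarized variation of integral Hodge structure on $B(\CC)$ which is, up to a
Tate twist, of type $\{(1,0),(0,1)\}$ or of K3 type. Then the period map of
$\HH$ is constant.
\end{proposition}
\begin{proof}
A finite covering space of $B(\CC)$ comes from a finite \'etale cover of $B$, and
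by Lemma \ref{lemma:lift} we may pass to such a cover. In the first case we may
thus assume that $\HH$ has a level $3$ structure. It then defines a holomorphic
map to a fine moduli space of polarized abelian varieties. By Borel's theorem
\cite{borel} this map is algebraic on the smooth locus of $B_\CC$, and hence on
all of the normal variety $B_\CC$. It is constant by Lemma \ref{lemma:constant}.

In the second case the Kuga--Satake construction \cite{deligne} attaches to $\HH$
a polarized variation of type $\{(1,0),(0,1)\}$ on a finite \'etale cover of $B$.
Its period map is that of $\HH$ followed by an embedding of period domains, and
so the first case applies.
\end{proof}

By a \emph{family} we shall mean a smooth proper morphism $f:\Xcal\to B$ onto a
normal variety whose fibers are canonically polarized surfaces. Its
\emph{variation} $\var(f)$ is the dimension of the image of $B$ in the coarse
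moduli space. This is also the rank of the Kodaira--Spencer map at a general
point.

\begin{proposition}\label{prop:curve}
If $f$ is a family whose base has dense integral points, then $\var(f)\ne 1$.
\end{proposition}
\begin{proof}
The moduli stack of canonically polarized surfaces with given invariants is a
separated Deligne--Mumford stack of finite type over $\Qbar$. Suppose that
$\var(f)=1$ and let $\Ccal$ be the normalization of the closure of the image of
$B$ in this stack. It is a smooth Deligne--Mumford curve, and since $B$ is
normal, we have a dominant morphism $B\to\Ccal$. According to Behrend and Noohi
\cite{bn}, $\Ccal$ has a connected finite \'etale cover $\Ccal'$ that is either
an ordinary curve or a weighted projective line.

A component of $B\times_\Ccal\Ccal'$ has dense integral points and dominates
$\Ccal'$. So by Lemma \ref{lemma:constant}, $\Ccal'$ is not a curve of negative
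Euler characteristic. In every other case $\Ccal'$ receives a nonconstant
morphism from $\GG_m$ or from an elliptic curve. But a smooth family of
canonically polarized surfaces over either of these curves is isotrivial, by the
theorem of Migliorini and Kov\'acs \cite{migliorini, kovacs} (see also
\cite{vz}).
\end{proof}

\section{The geometric setting}

We begin by reducing the finiteness problem to a statement about families.

\begin{lemma}\label{lemma:reduction}
Let $\Scal$ be a collection of canonically polarized surfaces over $k$ with given
$K^2$ and $\chi(\Ocal)$ and with good reduction outside $\Sigma$. Then there are
finitely many families $f_i:\Xcal_i\to B_i$ such that
\begin{enumerate}
\item[(i)] each $B_i$ has dense integral points,
\item[(ii)] every member of $\Scal$ is isomorphic over $\Qbar$ to a fiber of some
$f_i$, and such fibers lie over a dense subset of each $B_i$.
\end{enumerate}
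If $\var(f_i)=0$ for all $i$, then $\Scal$ contains only finitely many
isomorphism classes over $k$.
\end{lemma}
\begin{proof}
Enlarge $\Sigma$ so that $\ofr$ is a principal ideal domain. On a canonically
polarized surface in any characteristic, $5K$ is very ample and has no higher
cohomology \cite{bombieri, ekedahl}. So the model of a member of $\Scal$ embeds
in a fixed projective space over $\ofr$, with a fixed Hilbert polynomial. It
thus defines an $\ofr$-point of the open subscheme $\Hcal$ of the Hilbert scheme
that parametrizes canonically polarized surfaces. Each irreducible component of
the closure of these points in $\Hcal_\Qbar$ has dense integral points, and we
take for the $B_i$ the normalizations of these components.

If $\var(f_i)=0$ for all $i$, then $\Scal$ contains finitely many isomorphism
classes over $\Qbar$. Fix a member $X_0$ with model $\Xcal_0$, and enlarge
$\Sigma$ so that $\Aut(\Xcal_0)$ is finite \'etale over $\ofr$. Suppose that a
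member $X$ with model $\Xcal$ becomes isomorphic to $X_0$ over a finite extension
of $k$. The fibers of these models are not ruled, so by the theorem of Matsusaka
and Mumford \cite{mm} the isomorphism extends over the integral closure of $\ofr$
in that extension. Hence $\Isom(\Xcal_0,\Xcal)$ is a torsor under
$\Aut(\Xcal_0)$. This torsor determines $X$, and by Hermite's theorem there are
only finitely many such torsors.
\end{proof}

From here until Corollary \ref{cor:bound}, $f:\Xcal\to B$ is a family whose base
has dense integral points. We shall apply Proposition \ref{prop:vhs} to fixed
curves in the fibers and to unramified covers of the fibers.

\begin{lemma}\label{lemma:fixed}
There is a nonempty open $B^\circ\subset B$ such that the irreducible curves that
are pointwise fixed by an involution of a fiber over $B^\circ$ fall into finitely
many isomorphism classes.
\end{lemma}
\begin{proof}
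The scheme of involutions of the fibers is finite and unramified over $B$. Let
$B^\circ$ be the complement of the images of those irreducible components that
do not dominate $B$. Since $B$ is normal, each of the other components is finite
\'etale over $B$. Over such a component the fixed locus of the tautological
involution is smooth and proper. After a further finite \'etale base change, its
part of relative dimension one is a disjoint union of smooth families of
connected curves. Their periods are constant by Proposition \ref{prop:vhs}, and
we conclude with the Torelli theorem for curves.
\end{proof}

\begin{lemma}\label{lemma:cover}
Let $Y$ be a connected unramified Galois cover of a fiber of $f$ whose group $G$
is finite and acts faithfully on $H^2(Y,\QQ)$. Then after a finite \'etale base
change, $Y$ extends to an unramified $G$-cover of $\Xcal$.
\end{lemma}
\begin{proof}
Consider the triples that consist of a point $b\in B(\CC)$, a $G$-cover $Y_b$ of
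$X_b$ of the given topological type, and a basis modulo $3$ of
$H^2(Y_b,\ZZ)/\text{torsion}$. A nontrivial lattice automorphism of finite order
is nontrivial modulo $3$, so these triples have no automorphisms. As $f$ is
topologically locally trivial, they make up a finite covering space of $B(\CC)$
over which the $Y_b$ glue. Both covers are algebraic and defined over $\Qbar$ by
the Riemann existence theorem.
\end{proof}

\begin{definition}
A \emph{K3 twist} on a canonically polarized surface $X$ is a line bundle $\eta$
with $\eta^{\otimes 2}\cong\Ocal_X$ and $h^0(\omega_X\otimes\eta)=1$. The unique
member $C$ of $|\omega_X\otimes\eta|$ is its \emph{canonical curve}.
\end{definition}

So if $p_g=1$, the trivial bundle is a K3 twist. Contraction with a $2$-form that
defines $C$ gives an isomorphism $T_X(C)\cong\Omega^1_X\otimes\eta$, and hence an
exact sequence
\begin{equation}\label{eq:basic}
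0\to T_X\to\Omega^1_X\otimes\eta\to\Omega^1_X\otimes\eta|_C\to 0.
\end{equation}

\begin{proposition}\label{prop:kernel}
Let $X$ be the fiber of $f$ over a smooth point of $B$ and let $\eta$ be a K3
twist on $X$ with canonical curve $C$. Then the Kodaira--Spencer map at that
point takes its values in the kernel of $H^1(T_X)\to H^1(T_X(C))$. In particular,
its rank is at most $h^0(\Omega^1_X\otimes\eta|_C)$.
\end{proposition}
\begin{proof}
If $\eta$ is trivial, let $\HH$ be the primitive second cohomology of the fibers.
Otherwise $\eta$ defines an unramified double cover of $X$, which carries a
nonzero anti-invariant $2$-form. By Lemmas \ref{lemma:cover} and
\ref{lemma:lift} we may assume that this cover extends over $\Xcal$, and we let
$\HH$ be the anti-invariant part of its second cohomology. In either case $\HH$
is a polarized variation of K3 type, and so its period map is constant by
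Proposition \ref{prop:vhs}. The derivative of that period map is the
Kodaira--Spencer map followed by the cup product
$H^1(T_X)\to H^1(\Omega^1_X\otimes\eta)$ with a generator of
$H^0(\omega_X\otimes\eta)$. This cup product is the map induced by
\eqref{eq:basic}, and both assertions follow.
\end{proof}

\begin{corollary}\label{cor:bound}
Consider the canonically polarized surfaces over $k$ with given $K^2$ and
$\chi(\Ocal)$ and with good reduction outside $\Sigma$ that admit over $\Qbar$ a
K3 twist with smooth canonical curve. Their Zariski closure in the moduli space
has dimension at most $K^2+1$, and at most $K^2$ if they have $p_g=0$.
\end{corollary}
\begin{proof}
If $C$ is smooth, then it is connected of genus $K^2+1$, and
$\Omega^1_X\otimes\eta|_C$ is an extension of $\omega_C\otimes\eta$ by a line
bundle of negative degree. So it has at most $K^2+1$ independent sections. If
$p_g=0$, then $\eta$ is nontrivial. So is $\eta|_C$, because the preimage of the
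ample curve $C$ in the double cover is connected, and the bound drops to $K^2$.
Now apply Proposition \ref{prop:kernel} to the families of Lemma
\ref{lemma:reduction}.
\end{proof}

Every component of the moduli space has dimension at least $10\chi(\Ocal)-2K^2$.
So these surfaces are not dense in any component if $q=0$, $p_g=1$ and
$K^2\le 6$, or if $p_g=0$ and $K^2\le 3$.

\section{Surfaces with $K^2=1$}

A minimal surface of general type with $K^2=1$ has $q=0$ and $p_g\le 2$
\cite{bombieri}. If $p_g=0$, then its first integral homology group is cyclic of
order at most $5$ \cite{miyaoka, reid}.

\begin{theorem}\label{thm:main}
Let $k$ be a number field and $\Sigma$ a finite set of its primes. Up to
isomorphism over $k$, there are only finitely many canonically polarized surfaces
$X$ over $k$ with $K_X^2=1$ and good reduction outside $\Sigma$ for which
$p_g(X)>0$ or $H_1(X(\CC),\ZZ)$ has order $2$, $4$ or $5$.
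\end{theorem}

The proof occupies the rest of this section. Let $f:\Xcal\to B$ be a family of
such surfaces whose base has dense integral points. By Lemma
\ref{lemma:reduction} we must show that $\var(f)=0$, and by Proposition
\ref{prop:curve} it is enough to show that $\var(f)\le 1$.

\subsection*{The case $p_g=2$}
Here a fiber $X$ is a hypersurface $z^2=F(x_0,x_1,y)$ of degree $10$ in
$\PP(1,1,2,5)$ with $\omega_X=\Ocal_X(1)$ \cite{horikawa}. The curve $D$ defined
by $z=0$ is pointwise fixed by an involution, and $\omega_D=\Ocal_D(6)$. So $D$
determines $\Ocal_D(1)$ up to finitely many choices. Each choice determines the
graded ring
\[
\textstyle\bigoplus_n H^0(\Ocal_D(n))=\CC[x_0,x_1,y]/(F),
\]
and hence $X$. It follows from Lemma \ref{lemma:fixed} that $\var(f)=0$.

\subsection*{Godeaux surfaces with $2$-torsion}
Let $\eta$ be a line bundle of order two on a fiber $X$. Riemann--Roch gives
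$h^0(\omega_X\otimes\eta)\ge 1$. Two independent sections would produce three
independent sections of $\omega_X^{\otimes 2}$, whereas
$h^0(\omega_X^{\otimes 2})=2$. So $\eta$ is a K3 twist. In view of Proposition
\ref{prop:kernel}, this case is settled by the next lemma, in which the canonical
curve $C$ may be singular.

\begin{lemma}\label{lemma:godeaux}
We have $h^0(\Omega^1_X\otimes\eta|_C)\le 1$.
\end{lemma}
\begin{proof}
Since $K_X$ is ample and $K_X\cdot C=C^2=1$, the curve $C$ is reduced and
irreducible of arithmetic genus two. Its preimage in the double cover defined by
$\eta$ is ample and hence connected. So $\eta|_C$ is nontrivial and $C$ is not
simply connected.

Let $\nu:\tilde C\to C$ be the normalization, let $g$ be the genus of $\tilde C$
and let $P\subset\tilde C$ be the reduced preimage of the singular locus. Under
$\Omega^1_X\otimes\eta\cong T_X(C)$, the forms that pull back to zero on
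$\tilde C$ correspond to the vectors tangent to $C$. Writing $\Theta_C$ for the
sheaf of derivations of $\Ocal_C$, we thus have an exact sequence
\[
0\to H^0(\Theta_C(C))\to H^0(\Omega^1_X\otimes\eta|_C)\to
H^0(\omega_{\tilde C}\otimes\nu^*\eta).
\]
A derivation of $\Ocal_C$ lifts to a vector field on $\tilde C$ that vanishes on
$P$, because its local flow fixes the singular points. So the first term embeds
in $H^0(L)$, where $L=T_{\tilde C}(-P)\otimes\nu^*\Ocal_X(C)$ has degree
$3-2g-\deg P$. We go through the possibilities.

If $g=2$, then $\deg L<0$ and the last term has dimension one.

If $g=1$ and $C$ has a node, then $\deg L<0$ and the last term has dimension at
most one.

If $g=1$ and $C$ has a cusp, then $\deg L=0$. As $\nu$ is a homeomorphism,
$\nu^*\eta$ is nontrivial and the last term vanishes.

If $g=0$, then the last term vanishes, and we are done when $\deg P\ge 3$. Since
$C$ is not simply connected, the only other possibility is that $C$ has a single
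singular point, with two branches and $\delta$-invariant two. This is a tacnode.
Its local ring consists of the pairs of functions of a parameter $t$ that agree
modulo $t^2$, so a derivation has the same linear part on both branches. This
imposes a nontrivial relation between the values of a section of $L$ at the two
points of $P$. As $L\cong\Ocal_{\PP^1}(1)$, the first term has dimension at most
one.
\end{proof}

\subsection*{The case $p_g=1$}
We use Catanese's normal form (\cite{cat80}, Theorem 1.7, Proposition 1.8 and
Lemma 2.1). A fiber $X$ lies in the smooth locus of $\PP=\PP(1,2,2,3,3)$, with
coordinates $x,y_1,y_2,z_1,z_2$. Its canonical ring is the quotient of the
coordinate ring by two sextics
\begin{equation}\label{eq:normal}
E_1=z_1^2+xz_2A_1+F_1,\qquad E_2=z_2^2+xz_1A_2+F_2,
\end{equation}
where the $A_i$ are linear and the $F_i$ cubic forms in $y_0:=x^2$, $y_1$ and
$y_2$. The canonical curve is given by $x=0$. We denote reduction modulo $x$ by a
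bar. The binary cubics $\bar F_1$ and $\bar F_2$ are coprime. If $A_1=A_2=0$,
then $X$ is called a \emph{Kunev surface}.

Kunev surfaces lie in fibers of dimension two of the period map \cite{cat79,
todorov}. The converse goes back to Usui \cite{usui}. We give a direct proof of
the version that we need.

\begin{lemma}\label{lemma:kunev}
If $\var(f)\ge 2$, then the general fiber of $f$ is a Kunev surface.
\end{lemma}
\begin{proof}
We work near a general point of $B$, with fiber $X$. There we may write the
family in the form \eqref{eq:normal} with holomorphically varying coefficients.

A pair of sextics $\dot E=(\dot E_1,\dot E_2)$ is a section of the normal bundle
of $X$ and so has a class in $H^1(T_X)$. Since $H^1(\Ocal_X(n))=0$ for $n=0,1$,
the Euler sequence shows that for these $n$ the sections of $T_\PP(n)|_X$ are
given by derivations of degree $n$ of the coordinate ring. Hence the class of
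$\dot E$ is zero precisely when $\dot E_i\equiv v_0(E_i)$ modulo $(E_1,E_2)$ for a
derivation $v_0$ of degree zero. We then call $\dot E$ \emph{trivial}. Likewise,
the class lies in the kernel of $x:H^1(T_X)\to H^1(T_X(1))$ precisely when
$x\dot E_i\equiv v(E_i)$ for a derivation $v$ of degree one.

Subtracting a multiple of $x$ from $v$ changes $\dot E$ by a trivial pair. We may
therefore take
\[
v=m\,\partial_x+z_1u_1+z_2u_2+n_1\partial_{z_1}+n_2\partial_{z_2},
\]
where $m$ is a linear and the $n_i$ are quadratic forms in $y_1,y_2$, and the
$u_i$ are constant linear combinations of $\partial_{y_1}$ and $\partial_{y_2}$.
The elements of degree $7$ of $(E_1,E_2)$ are divisible by $x$, so the condition
on $v$ is that $x$ divide $v(E_1)$ and $v(E_2)$. This amounts to
$2n_i=-u_i(\bar F_i)$ and
\begin{equation}\label{eq:kernel}
m\bar A_1=-u_2(\bar F_1),\qquad m\bar A_2=-u_1(\bar F_2).
\end{equation}
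Let $V$ be the space of solutions $(m,u_1,u_2)$. By Proposition
\ref{prop:kernel}, every Kodaira--Spencer class of $f$ at $X$ is the class of
$v(E)/x$ for some $v\in V$. In particular $\dim V\ge 2$.

Over a multiple root of $\bar F_1$ there is a point of $X$ with $x=z_1=0$, and at
that point $dE_1=z_2\bar A_1\,dx$. Since $X$ is smooth, $\bar A_1$ does not
vanish at a multiple root of $\bar F_1$. This allows us to solve the first
equation of \eqref{eq:kernel}. If $\bar A_1=0$, then $\bar F_1$ is squarefree, so
that $u_2=0$ and $m$ is arbitrary. If $\bar A_1\ne 0$, then the equation says
that $u_2(\bar F_1)$ vanishes at the root of $\bar A_1$. This is a nontrivial
condition on $u_2$, so the solutions $(m,u_2)$ form a line, on which $m$ is
identically zero precisely when $\bar F_1$ is a cube. The second equation is
similar. We find that $\dim V\le 2$, with equality only in the following two
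mutually exclusive cases:
\begin{enumerate}
\item[(a)] $\bar F_1$ and $\bar F_2$ are both cubes;
\item[(b)] $\bar A_1=\bar A_2=0$.
\end{enumerate}
So $\dim V=2$, one of these cases holds for all fibers near $X$, and for every
$v\in V$ the pair $v(E)/x$ is the sum of a trivial pair and a derivative
$\dot E$ of the equations along the family.

Suppose we are in case (a). We may assume that $\bar F_i=y_i^3$ for $X$. Let
$p\in X$ be the point with $x=y_1=z_1=0$. The coefficient $a$ of $y_2$ in $A_1$
is nonzero. Since $\bar F_1$ remains a cube along the family, $\dot E_1$ vanishes
at $p$. So does the first member of a trivial pair, because $dE_1$ is
proportional to $dx$ at $p$ and $v_0(x)$ is a multiple of $x$. But for the
element $v=z_2\partial_{y_2}-\tfrac32y_2^2\partial_{z_2}$ of $V$ we have
\[
\big(v(E_1)/x\big)(p)=az_2^2-\tfrac32ay_2^3=-\tfrac52ay_2^3\ne 0.
\]
So case (a) does not occur.

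In case (b) we have $A_i=a_ix^2$ along the family. The monomials $xz_2y_1$ and
$xz_2y_2$ then appear neither in $\dot E_1$ nor in the first member of a trivial
pair. On the other hand, $v=y_1\partial_x$ lies in $V$ and
\[
v(E_1)/x=3a_1xz_2y_1+2y_1\,\partial F_1/\partial y_0.
\]
Hence $a_1=0$, and by symmetry $a_2=0$.
\end{proof}

Suppose now that $\var(f)\ge 2$, so that the general fiber $X$ is a Kunev
surface. The curve $D\subset X$ defined by $z_1=0$ is pointwise fixed by the
involution $z_1\mapsto -z_1$. It is therefore smooth, and it has genus $7$. It is
a double cover of the smooth cubic $F_1=0$ in the plane with coordinates
$y_0,y_1,y_2$, branched at the twelve points where $y_0F_2=0$.

Given $D$, there are only finitely many choices for the covering involution and
for the three branch points with $y_0=0$. These choices determine the plane cubic
$F_1=0$ and the line $y_0=0$ up to projective equivalence. The other nine branch
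points determine the pencil spanned by $F_1$ and $F_2$. So the Kunev surfaces with
a given $D$ depend on at most one parameter. Lemma \ref{lemma:fixed} now gives
$\var(f)\le 1$, a contradiction. This settles the case $p_g=1$.

\subsection*{Godeaux surfaces with $5$-torsion}
By Miyaoka \cite{miyaoka} and Reid \cite{reid}, the unramified cyclic cover of
degree $5$ of a fiber $X$ is canonically embedded as a smooth quintic
$Y\subset\PP^3$. A generator $\sigma$ of the covering group acts on suitable
coordinates by $x_i\mapsto\zeta^ix_i$ ($i=1,\dots,4$), with $\zeta$ a primitive
fifth root of unity. As the action on $Y$ is free, the equation $F$ of $Y$
contains each $x_i^5$. In particular $F$ is invariant.

By Lemma \ref{lemma:cover} we may assume that these covers form a family over
$B$. The coordinates $x_i$ and the equation $F$ are local generators of five line
bundles on $B$. By Lemma \ref{lemma:lift} we may pass to the associated
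$\GG_m$-torsors, which does not change $\var(f)$. Then $F$ is a form whose
coefficients are regular functions on $B$, and
\[
x_0^5+F(x_1,x_2,x_3,x_4)=0
\]
defines a smooth family of quintic threefolds $W$ over $B$. (The passage to a
cyclic cover of $\PP^3$ is modeled on the treatment of sextics in \cite{jl2}.)
We let $\sigma$ fix $x_0$. It then has determinant one and so acts trivially on
$H^{3,0}(W)$. The orthogonal complement of the invariants in $H^3(W,\ZZ)$ is
therefore a polarized variation of type $\{(2,1),(1,2)\}$. By Proposition
\ref{prop:vhs} its period map is constant.

Let $R$ be the Jacobian ring of $x_0^5+F$ at a smooth point of $B$ and let
$\dot F$ be the derivative of $F$ along a tangent vector. Following Griffiths
\cite{griffiths}, we have $\sigma$-equivariant isomorphisms $H^{2,1}(W)\cong R_5$
and $H^{1,2}(W)\cong R_{10}$, under which the derivative of the period map is, up
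to a nonzero constant, multiplication by $\dot F$. So $\dot F$ annihilates in $R$
every quintic monomial that is not $\sigma$-invariant.

Consider the linear function $\lambda(H)=\dot FH\in R_{15}\cong\CC$ on the forms
$H$ of degree $10$. A monomial of degree $10$ that is not a power of one variable
is divisible by $Qx_ix_j$ for some quartic monomial $Q$ and some $i\ne j$. The
five variables have distinct characters, so $Qx_i$ or $Qx_j$ is not invariant.
Hence $\lambda$ vanishes on every such monomial. It also vanishes on
$x_i^6\,\partial_{x_i}(x_0^5+F)$, which is a nonzero multiple of $x_i^{10}$ plus
a combination of such monomials. So $\lambda=0$. By Macaulay's theorem the
pairing $R_5\times R_{10}\to R_{15}$ is perfect, and so $\dot F=0$ in $R$.

This means that $\dot F$ lies in the Jacobian ideal of $F$, so that the
Kodaira--Spencer class of the deformation of $Y$ is zero. As $H^1(T_X)$ embeds in
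$H^1(T_Y)$, we conclude that $\var(f)=0$. This completes the proof of Theorem
\ref{thm:main}. \qed

\begin{remark}
For a Godeaux surface with $3$-torsion, each of the two nontrivial eigenspaces in
the second cohomology of the triple cover has Hodge numbers $(1,9,1)$. Their sum
is a Hodge structure with $h^{2,0}=2$, to which Proposition \ref{prop:vhs} does
not apply. We have no substitute for it, either here or when the torsion is
trivial.
\end{remark}

\end{document}
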